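# Polynomial growth of Sobolev norms for the defocusing nonlinear Schrödinger equation in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct arbitrarily small smooth solutions of the unforced defocusing NLS in a uniform planar magnetic field whose $H^s$ norms exceed $t^{cs-1}$, for every $s$ and all large $t$. Such data are dense, and generic smooth data show this growth along a sequence of times. The linear dependence of the exponent on $s$ is optimal in the magnetic Sobolev scale. The growth result extends to non-constant Iwatsuka fields. We also prove arbitrarily large finite growth from small data for the Gross–Pitaevskii equation in a harmonic trap.

## 1. Introduction

Fix an integer $\sigma\ge1$, write $D=-i\partial$, and consider on $\mathbb R^2$
$$
i\partial_tu=Hu+|u|^{2\sigma}u,\qquad H=\tfrac12\big(D_x^2+(D_y+x)^2\big)-\tfrac12 .\tag{1}
$$
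Every nonzero constant magnetic field and every defocusing coupling reduce to (1) by scaling, reflection and a phase. Let $\|\cdot\|$ be the $L^2$ norm, and put
$$
\|u\|_{\mathcal H^s}=\|(1+H)^{s/2}u\|,\qquad \|u\|_{\Sigma^m}=\sum_{i+j+k\le m}\|x^i\partial_x^j\partial_y^ku\|,\qquad \Sigma^\infty=\bigcap_m\Sigma^m .
$$
The norms $\mathcal H^s$ are gauge invariant and conserved by the linear flow. Data in $\Sigma^\infty$ give global solutions in $\Sigma^\infty$.

Richman and Sparber [RS] studied the strong field limit of this equation in the spaces $\Sigma^m$. They proved that, on bounded time intervals, solutions stay confined near the $y$-axis and follow an averaged equation without dispersion. See [FMS, Ka] for three-dimensional results. We ask whether confinement, in space and in frequency, lasts for all time. This is the magnetic version of Bourgain's problem on the growth of Sobolev norms [B2].

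### Previous results

For defocusing cubic NLS on $\mathbb T^2$, polynomial upper bounds go back to Bourgain [B1], who conjectured that the true growth is $O(t^\epsilon)$ [B2]. The main lower bounds for the cubic equation are as follows.

* Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT] obtained arbitrarily large finite growth on $\mathbb T^2$. Guardia and Kaloshin [GK] estimated the time needed.
* Hani, Pausader, Tzvetkov and Visciglia [HPTV] obtained growth $\exp(c\sqrt{\log\log t})$ along a sequence of times on $\mathbb R\times\mathbb T^2$, for large $s$.
* In a recent preprint, Chen [C1] constructs for each $s>1$ an $H^s(\mathbb T^2)$ solution whose norm tends to infinity. For $s>2$ he obtains the rate $\exp(c\sqrt{\log t/\log\log t})$.

These rates are subpolynomial, and the datum is chosen for a given $s$. Unbounded orbits are also known for the Szegő equation [GG], the half-wave equation [C2], coupled lowest Landau level systems [ST], and Schrödinger equations with prescribed time-dependent coefficients [M, FR, Cha, BGMRV]. I know of no earlier unbounded orbit for (1). Nor do I know of polynomial growth for an unforced, energy-subcritical, defocusing NLS in a norm conserved by its linear flow.

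### New results

Let $\mathcal P_R$ be the set of three projections $\mathbf 1_{H\ge R^2}$, $\mathbf 1_{|D_y|\ge R}$, $\mathbf 1_{|x|\ge R}$.

**Theorem 1.** There is $c_0=c_0(\sigma)>0$ with the following property. For a dense set of data in $\Sigma^\infty$, the solution of (1) satisfies, for all sufficiently large $t$,
$$
\|\Lambda u(t)\|>t^{-1}\qquad\text{for each }\Lambda\in\mathcal P_{t^{c_0}}.\tag{2}
$$
In particular, at these times and simultaneously for all $s\ge0$,
$$
\min\big(\|u(t)\|_{\mathcal H^s},\ \|u(t)\|_{H^s},\ \||x|^su(t)\|\big)\ge t^{c_0s-1}.
$$
The data for which (2) holds along some sequence $t\to\infty$ form a dense $G_\delta$ subset of $\Sigma^\infty$.

Thus magnetic confinement fails at a polynomial rate, and the analogue of Bourgain's subpolynomial conjecture is false for (1). An adaptation of the modified energies of [PTV1] shows that the exponent has the right order in $s$.

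**Proposition 2.** Every solution with data in $\Sigma^\infty$ satisfies $\|u(t)\|_{\mathcal H^s}\le C_{s,u(0)}(1+t)^{s-1}$ for $s\ge1$ and $t\ge0$.

Next let $H_\beta$ be $H$ with $D_y+x$ replaced by $D_y+\beta(x)$, and let $\mathcal H^\infty_\beta=\bigcap_m\operatorname{Dom}H_\beta^m$.

**Theorem 3 (Iwatsuka fields).** Suppose that $\beta'$ is smooth and bounded with all its derivatives, and that $\beta'(x)\to1$ as $x\to+\infty$. For a dense set of data in $\mathcal H_\beta^\infty$, the solution of $i\partial_tu=H_\beta u+|u|^2u$ satisfies
$$\|(1+H_\beta)^mu(t)\|\ge t^{2c_0m-1}$$
for each $m\in\mathbb N$ and all $t\ge t_m$.

For the harmonic trap, polynomial upper bounds are known [PTV2], and growth is known in the presence of a time-dependent potential [Cha]. We obtain an unforced analogue of [CKSTT].

**Theorem 4 (harmonic trap).** There is $s_0$ such that for all $s>s_0$ and $\epsilon>0$, the equation $i\partial_t\psi=(-\Delta+x^2+y^2)\psi+|\psi|^2\psi$ has a radial Schwartz solution for which $\|(-\Delta+x^2+y^2)^{s/2}\psi(t)\|$ is at most $\epsilon$ at $t=0$ and at least $1/\epsilon$ at some later time.

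The constants $c_0$ and $s_0$ are not optimized, and no growth is claimed for $s$ near $1$. Theorem 1 uses the unbounded $y$-direction and does not address Bourgain's conjecture on the torus.

### The mechanism

We build a linear accelerator out of solitary waves. Place a long chain of Gaussians along the $y$-axis. A much weaker wave sees the chain as a wall and travels along it as an edge state, with one dispersion curve for each Landau level.

Each Gaussian can be put on a small cyclotron orbit by an exact symmetry of (1), going back to Kohn [Ko]. We choose these orbits so that the $n$-th section of the chain moves the weak wave from level $n$ to level $n+1$. Level $N$ is then reached in time polynomial in $N$, starting from a level that is only a power of $\log N$.

As in [M], a resonant time average drives the transfer. Here the drive is part of the solution. It can be controlled because the linearized averaged equation at the chain is unitary up to one Jordan block per Gaussian. Finally we place one accelerator for each $N$ along the axis.

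## 2. Preliminaries

We write $\langle f,g\rangle=\int f\bar g$ and $\mathcal N(u)=|u|^{2\sigma}u$. Unless indicated otherwise, constants $c,C>0$ depend only on $\sigma$.

### The Cauchy problem

Put $\nabla_A=(\partial_x,\partial_y+ix)$. For integer $m$, $\|u\|_{\mathcal H^m}\asymp\sum_{j\le m}\|\nabla_A^ju\|$. The diamagnetic inequality gives
$$
\|u\|_{L^p}\lesssim_p\|u\|^{2/p}\|u\|_{\mathcal H^1}^{1-2/p},\qquad 2\le p<\infty.\tag{3}
$$
The kernel of $e^{-itH}$ has modulus $(4\pi|\sin(t/2)|)^{-1}$, so the usual Strichartz estimates hold on bounded intervals. Equation (1) is globally well posed in $\mathcal H^1$ and conserves mass and the energy $\langle Hu,u\rangle+\frac1{\sigma+1}\int|u|^{2\sigma+2}$; see [Mi]. Uniqueness holds in $L^\infty_t\mathcal H^1$, since the difference $d$ of two solutions with the same data obeys $\|d\|_{L^4(I\times\mathbb R^2)}\lesssim|I|^{1/2}\|d\|_{L^4(I\times\mathbb R^2)}$.

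We recall why regularity persists. Let $I=[t_0,t_0+1]$. Strichartz estimates for $\nabla_Au$ and Sobolev embedding for $|u|$ bound $u$ in $L^q(I;L^\infty)$, for every $q<\infty$, in terms of mass and energy. The Moser estimate $\|\mathcal N(u)\|_X\lesssim\|u\|_\infty^{2\sigma}\|u\|_X$ holds for $X=\mathcal H^m$ and $X=\Sigma^m$. Gronwall's lemma therefore propagates these spaces, and for $j\ge1$
$$
\|u\|_{L^\infty(I;\mathcal H^j)}+\|\nabla_A^ju\|_{L^4(I\times\mathbb R^2)}\lesssim\|u(t_0)\|_{\mathcal H^j},\tag{4}
$$
with constants depending on $j$, mass and energy.

### Landau levels and Gaussians

We have $H=a^*a$, where $a=(x+D_y+\partial_x)/\sqrt2$ and $[a,a^*]=1$. Let $\Pi_n$ be the projection on level $n$, that is, on $\ker(H-n)$. Taking the unitary Fourier transform in $y$, write
$$\hat u(x,\xi)=\sum_{n\ge0}u_n(\xi)\chi_n(x+\xi),$$
where $\chi_n$ are the normalized Hermite functions. The operator $a^*$ moves the coefficient $u_n$ to level $n+1$ and multiplies it by $\sqrt{n+1}$.

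Level zero has the orthogonal basis $(x-iy)^kG$, $k\ge0$, where
$$G=e^{-(x^2+y^2)/4-ixy/2},\qquad\|G\|^2=2\pi .$$
Let $\mathcal T_bu=u(x,y-b)$ and $\mathcal D_\alpha=\exp(\alpha a^*-\bar\alpha a)$. The latter is translation by $\sqrt2(\operatorname{Re}\alpha,-\operatorname{Im}\alpha)$ followed by multiplication by a unimodular function. Both commute with $\mathcal N$. Moreover $\mathcal T_b$ commutes with $H$, and $e^{-itH}\mathcal D_\alpha=\mathcal D_{e^{-it}\alpha}e^{-itH}$. Hence both commute with the averaged nonlinearity
$$F(u)=\frac1{2\pi}\int_0^{2\pi}e^{itH}\mathcal N(e^{-itH}u)\,dt .$$

Set $\omega=1/(\sigma+1)$ and $h_0=(\sigma+1)\sum_n\Pi_n|G|^{2\sigma}\Pi_n$. Then
$$
F(G)=\omega G,\qquad h_0G=G,\qquad F'(G)r=h_0r+\frac{\sigma\omega}{2\pi}\,\overline{\langle r,G\rangle}\,G.\tag{5}
$$
The first two identities follow from $\Pi_0(|G|^{2\sigma}G)=\omega G$. In the antilinear part of $F'(G)$, input level $n$ and output level $m$ carry the phase $e^{it(n+m)}$, so only $n=m=0$ survives averaging. Its matrix in the basis above is $\sigma\int|G|^{2\sigma+2}(x+iy)^{k+l}$, which vanishes unless $k=l=0$. This proves (5).

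### Chains

From now on $N$ is a large integer, and
$$L=\log N,\qquad n_0=\lceil L^{16}\rceil .$$
A quantity is *negligible* if it is $O_k(N^{-k})$ for every $k$. Given numbers $|\alpha_j|\le1$, $|j|\le J$, define the *chain* $U$ and its bounded self-adjoint operator $h$ by
$$
G_j=\mathcal T_{jL}\mathcal D_{\alpha_j}G,\qquad U=\sum_{|j|\le J}G_j,\qquad h=\sum_{|j|\le J}\mathcal T_{jL}\mathcal D_{\alpha_j}h_0\mathcal D_{\alpha_j}^*\mathcal T_{jL}^* .
$$
Equivalently,
$$
h=\frac{\sigma+1}{2\pi}\int_0^{2\pi}e^{itH}\Big(\sum_{|j|\le J}|e^{-itH}G_j|^{2\sigma}\Big)e^{-itH}dt.\tag{6}
$$
The function $|e^{-itH}G_j|$ is a translate of $|G|$ centered within $\sqrt2$ of $(0,jL)$. The functions $e^{-itH}G_j$ are uniformly bounded in each $\Sigma^m$.

## 3. Edge states

On level $n$, the operator $h_0$ acts on coefficients through the real symmetric kernel
$$
K_n(\xi',\xi)=\frac{\sigma+1}{\sqrt{2\pi\sigma}}\,e^{-k^2/(2\sigma)}\int\chi_n(x+\xi')\chi_n(x+\xi)e^{-\sigma x^2/2}dx,\qquad k=\xi'-\xi .
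$$
Cauchy–Schwarz gives
$$
|\nabla^jK_n(\xi',\xi)|\lesssim(n+1)^{j/2}e^{-ck^2},\qquad j\le2.\tag{7}
$$
Define the dispersion curves and a reference energy by
$$E_n(\xi)=\frac{2\pi}LK_n(\xi,\xi),\qquad E=\frac{2\pi}{LN}.$$

**Lemma 5.** There are numbers $\xi_n=-\sqrt{2n}+O(\sqrt L)$, $n_0\le n\le N$, with the following properties. Here $k_n=\xi_{n+1}-\xi_n$, and statements involving $\xi_{n+1}$ are for $n<N$.

**(a)** $E_n(\xi_n)=E$ and $|k_n|\asymp n^{-1/2}$.

**(b)** The real numbers
$$v_n=E_n'(\xi_n),\qquad\gamma_n=\frac{2\pi}L\sqrt{n+1}\,(K_n-K_{n+1})(\xi_{n+1},\xi_n)$$
satisfy $v_n\asymp|\gamma_n|\asymp E\sqrt L$. In particular $N^{-2}\le v_n\le1$.

**(c)** $|E_{n+l}(\xi_n+lk_n)-E|\ge N^{-3}$ for $l=-1$ and $l=2$.

**(d)** If $|l|\le2$, $|\xi-\xi_n|\le2$ and $|k|\ge1/L$, then $|K_{n+l}(\xi+k,\xi)|\lesssim e^{-cL^2-ck^2}$.

Part (c) says that a drive tuned to the transition $n\to n+1$ is not resonant with the adjacent transitions. Part (d) says that edge states do not see the discreteness of the chain.

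*Proof.* **Step 1: an integral formula.** Mehler's formula states that, for $|z|<1$,
$$
\sum_nz^n\chi_n(p)\chi_n(p')=\frac1{\sqrt{\pi(1-z^2)}}\exp\Big(-\frac{1-z}{1+z}\frac{(p+p')^2}4-\frac{1+z}{1-z}\frac{(p-p')^2}4\Big).
$$
Perform the Gaussian integral in $x$ and apply Cauchy's formula with $z=e^{-w}$. With $\mu=(\xi+\xi')^2/8$ and any $\kappa>0$, we get
$$
K_n(\xi',\xi)=\int_{-\pi}^{\pi}\mathcal A(w)\exp\Big(nw-\mu\varphi(w)-\frac{k^2}{2\varphi(w)}\Big)d\theta,\qquad w=\kappa+i\theta.\tag{8}
$$
Here, with $q(z)=\sigma+2+(\sigma-2)z$ and a constant $C_\sigma>0$,
$$
\mathcal A(w)=\frac{C_\sigma}{\sqrt{(1-z)q(z)}},\qquad\varphi(w)=\frac{2\sigma(1-z)}{q(z)}=\Big(\frac1\sigma+\frac12\coth\frac w2\Big)^{-1}.
$$
Since $q\ne0$ on $|z|\le1$, for small $\kappa$ and $|\theta|\le\pi$ we have
$$\mathcal A(w)=Cw^{-1/2}(1+O(|w|)),\qquad\varphi(w)=w-w^2/\sigma+O(|w|^3),\qquad|1/\varphi(w)|\lesssim1/|w|,$$
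and
$$
\operatorname{Re}\varphi(w)\ge\varphi(\kappa)+c\theta^2,\qquad\operatorname{Re}\frac1{\varphi(w)}\ge\frac{c\kappa}{|w|^2}.\tag{9}
$$
For the first inequality in (9), note that $(\operatorname{Re}\varphi(w)-\varphi(\kappa))/\theta^2$ is continuous in $(\kappa,\theta)$. It is positive at $\kappa=0$, because $\operatorname{Re}\varphi(i\theta)=\sigma^{-1}(\sigma^{-2}+\frac14\cot^2\frac\theta2)^{-1}$. The second follows from $\operatorname{Re}\coth(w/2)=\sinh\kappa/(\cosh\kappa-\cos\theta)$.

**Step 2: the saddle point.** All estimates below are uniform in $n_0\le n\le N$. Take $k=0$ and
$$\mu=\xi^2/2=n+\rho\sqrt n,\qquad\rho>0,\qquad L/4\le\sigma\rho^2/4\le2L .$$
Choose the small $\kappa$ with $\mu\varphi'(\kappa)=n$. Then
$$\kappa=\frac{\sigma\rho}{2\sqrt n}+O(\rho^2/n),\qquad n\kappa-\mu\varphi(\kappa)=-\frac{\sigma\rho^2}4+o(1).$$
Substitute $\theta=\theta'/\sqrt n$. Since $\kappa\sqrt n\to\infty$, we have $w/\kappa\to1$ and $|w|\le\kappa(1+|\theta'|)$. The integrand in (8), divided by its value at $\theta=0$, tends to $e^{-\theta'^2/\sigma}$. By (9) it is $O(e^{-c\theta'^2})$. Dominated convergence gives
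$$
K_n(\xi,\xi)\asymp(\kappa n)^{-1/2}e^{-\sigma\rho^2/4}.\tag{10}
$$
Let $\langle\!\langle g\rangle\!\rangle$ denote the same integral with an extra factor $g(w)$, divided by $K_n(\xi,\xi)$. The same argument gives
$$
\langle\!\langle w\rangle\!\rangle=(1+o(1))\kappa,\qquad\langle\!\langle O(|w|^j)\rangle\!\rangle=O_j(\kappa^j).\tag{11}
$$
In particular
$$
\partial_\mu\log K_n(\xi,\xi)=-\langle\!\langle\varphi\rangle\!\rangle=-(1+o(1))\kappa<0.\tag{12}
$$
By (10), $K_n>1/N$ when $\sigma\rho^2/4=L/2$, and $K_n<1/N$ when $\sigma\rho^2/4=L$. So there is exactly one $\mu_n$ in our range with $K_n=1/N$, and it lies between these two points. Put $\xi_n=-\sqrt{2\mu_n}$. By (12), $v_n=(1+o(1))E\kappa|\xi_n|\asymp E\sqrt L$.

**Step 3: neighboring levels.** Take the brackets at $(n,\mu_n)$. By (8), the value of $NK_{n+l}$ at parameters $(\mu_n+m,k)$ is
$$
\big\langle\!\big\langle\exp\big(lw-m\varphi-k^2/(2\varphi)\big)\big\rangle\!\big\rangle.\tag{13}
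$$
For $l=1$, $k=0$ and $|m|\le3$, this equals $1+(1-m)(1+o(1))\kappa+O(\kappa^2)$. The intermediate value theorem and the uniqueness of $\mu_{n+1}$ give
$$m_n:=\mu_{n+1}-\mu_n=1+O(\kappa).$$
Since $m_n=k_n(\xi_n+\xi_{n+1})/2$, this proves (a).

At $(\xi_{n+1},\xi_n)$ we have $m=O(1)$ and $|k_n^2/\varphi|\lesssim k_n^2/\kappa=o(1)$. Thus
$$N(K_{n+1}-K_n)(\xi_{n+1},\xi_n)=\big\langle\!\big\langle(e^w-1)e^{-m\varphi-k_n^2/(2\varphi)}\big\rangle\!\big\rangle=(1+o(1))\kappa,$$
which completes (b).

For (c), set $X=w-m_n\varphi(w)$. Then $X=O(|w|^2)$, and $\langle\!\langle e^X\rangle\!\rangle=1$ by the definition of $\mu_{n+1}$. For both $l=-1$ and $l=2$,
$$\tfrac12(\xi_n+lk_n)^2-\mu_n=lm_n+k_n^2 .$$
The function inside the brackets in (13) is therefore
$$e^{lX-k_n^2\varphi}=1+l(e^X-1)-k_n^2w+O(|w|^4+k_n^2|w|^2).$$
As $\kappa^3=o(k_n^2)$, (11) yields
$$E_{n+l}(\xi_n+lk_n)-E=-(1+o(1))Ek_n^2\kappa .$$
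This proves (c).

**Step 4: proof of (d).** For $|k|\ge L$ use (7). For $1/L\le|k|\le L$ we have $\mu=n+O(L\sqrt n)$. Use (8) with $\kappa=n^{-1/2}$. By (9), the real part of the exponent is at most
$$CL-c\Big(n|w|^2+\frac{k^2\kappa}{|w|^2}\Big)\le CL-c|k|n^{1/4}\le CL-cL^3 .$$
Since $\int|\mathcal A|\,d\theta\lesssim1$, (d) follows. ∎

## 4. The accelerator

**Proposition 6.** There is an integer $p\ge1$ such that the following holds for all large $N$, with $J=N^{3p}$ and $T=3N^{p+10}$. There are a chain and a unit vector $w_0$ in level $n_0$ such that $\|w_0\|_{\Sigma^m}\lesssim_mL^{8m}$ for all $m$, and
$$\|\Lambda e^{-itH}e^{-i\tau h}w_0\|\ge\tfrac23\qquad\text{for }\tau\in[T,2T],\ t\in\mathbb R,\ \Lambda\in\mathcal P_{\sqrt N}.$$

*Proof.* Let $\delta=N^{-p}$. In this proof the exponents in bounds $N^C$ do not depend on $p$, which is chosen at the end.

**Step 1: the drive.** Fix a smooth function $\vartheta$ equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$. For $n_0\le n<N$ put
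$$\vartheta_n(Y)=\vartheta(Y-n),\qquad b_n(Y)=\frac{i\sqrt{v_nv_{n+1}}}{\gamma_n}\,\vartheta_n'(Y).$$
Put also $\vartheta_{n_0-1}\equiv\pi/2$ and $\vartheta_N\equiv0$. Terms containing $b_{n_0-1}$ or $b_N$ are omitted below. The functions $Z_n=v_n^{-1/2}\sin\vartheta_{n-1}\cos\vartheta_n$, $n_0\le n\le N$, satisfy
$$
-iv_nZ_n'+\gamma_{n-1}b_{n-1}Z_{n-1}+\gamma_n\bar b_nZ_{n+1}=0.\tag{14}
$$
To check this, note that on $[n,n+1]$ the only nonzero ones are $Z_n=v_n^{-1/2}\cos\vartheta_n$ and $Z_{n+1}=v_{n+1}^{-1/2}\sin\vartheta_n$.

Define the chain by
$$\alpha_j=\delta\sum_nb_n(\delta jL)e^{ik_njL}.$$
By Lemma 5(b), $|\alpha_j|\lesssim\delta$. Also $\alpha_j=0$ for $|j|>J$. Let $h^\infty$ be defined like $h$, with the sum over all $j\in\mathbb Z$. Taylor expand the potential in (6) in the $\alpha_j$. The remainder is bounded by $C\delta^2\sum_je^{-c(y-jL)^2}\lesssim\delta^2$. Hence, in operator norm,
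$$
h^\infty=h^{\rm per}+\delta\sum_n(B_n+B_n^*)+O(\delta^2),\tag{15}
$$
where
$$
h^{\rm per}=\sum_{j\in\mathbb Z}\mathcal T_{jL}h_0\mathcal T_{jL}^*,\qquad B_n=\sum_{j\in\mathbb Z}b_n(\delta jL)e^{ik_njL}\,\mathcal T_{jL}[a^*,h_0]\mathcal T_{jL}^* .
$$
These operators have norm $O(1)$, being time averages of bounded potentials. The commutator $[a^*,h_0]$ maps level $n$ to level $n+1$, with kernel $\sqrt{n+1}(K_n-K_{n+1})$.

**Step 2: wave packets.** For $f\in C_c^\infty(\mathbb R_Y)$, let $P_{n,\xi_*}f$ be the element of level $n$ with coefficient $\delta^{-1/2}\hat f((\xi-\xi_*)/\delta)$. This map preserves the $L^2$ norm. Call $f$ *tame* if $\|f\|_{H^2}+\|Yf\|\le N^C$.

Let $f$ be tame, $n_0\le n\le N$, $|l|\le2$ and $|\xi_*-\xi_n|\le1$. We claim that, with errors in $L^2$,
$$
h^{\rm per}P_{n+l,\xi_*}f=P_{n+l,\xi_*}\big(E_{n+l}(\xi_*)f-i\delta E_{n+l}'(\xi_*)f'\big)+O(N^C\delta^2),\tag{16}
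$$
$$
\begin{aligned}
B_mP_{n,\xi_n}f&=\tfrac{2\pi}L\sqrt{n+1}\,(K_n-K_{n+1})(\xi_n+k_m,\xi_n)\,P_{n+1,\xi_n+k_m}(b_mf)+O(N^C\delta),\\
B_m^*P_{n,\xi_n}f&=\tfrac{2\pi}L\sqrt n\,(K_{n-1}-K_n)(\xi_n-k_m,\xi_n)\,P_{n-1,\xi_n-k_m}(\bar b_mf)+O(N^C\delta).
\end{aligned}\tag{17}
$$

Each of the three operators has the form $\sum_jb(\delta jL)e^{ikjL}\mathcal T_{jL}\Gamma\mathcal T_{jL}^*$ with $|k|\le1/L$. Write $b(Y)=\int e^{i\zeta Y}d\mathfrak m(\zeta)$, where $\int(1+\zeta^2)\,d|\mathfrak m|\lesssim1$. For $h^{\rm per}$, $\mathfrak m$ is the Dirac mass at $0$. If $K$ is the kernel of $\Gamma$, Poisson summation shows that the operator sends the coefficient $g$ of the packet to
$$
\frac{2\pi}L\sum_{r\in\mathbb Z}\int K(\xi',\xi'-q)\,g(\xi'-q)\,d\mathfrak m(\zeta),\qquad q=k+\delta\zeta+\frac{2\pi r}L .
$$
Let $\xi=\xi'-q$, and let $\xi_*$ be the center of the packet.

Consider first $r\ne0$. The region $|\xi-\xi_*|\le1$, $\delta|\zeta|\le1/L$ is negligible by Lemma 5(d). The rest contributes $O(N^C\delta^2)$ by (7), because
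$$\|\mathbf 1_{|\xi-\xi_*|>1}g\|\le\delta^2\|f\|_{H^2},\qquad|\mathfrak m|\{\delta|\zeta|>1/L\}\lesssim\delta^2L^2 .$$
For $r=0$, Taylor expand $K$ at $(\xi_*+k,\xi_*)$, using (7) and $\|(\xi-\xi_*)^jg\|=\delta^j\|f^{(j)}\|$. Expansion to order one gives (16), and expansion to order zero gives (17).

We also have
$$
\|(h^\infty-h)P_{n+l,\xi_*}f\|\le N^C\delta^2.\tag{18}
$$
Indeed, the potential omitted from (6) is $O((1+|y|)/J)$, with $J=\delta^{-3}$. The group $e^{-itH}$ acts on a packet by a scalar, and $\|yP_{n+l,\xi_*}f\|\lesssim\delta^{-1}\|Yf\|+\sqrt N\|f\|$.

**Step 3: envelopes.** Let $M=N^{10}$, and fix $\Theta\in C_c^\infty((-2,-1))$ with $\|\Theta\|=1$. For $0\le S\le6M$ set
$$f_n(S,Y)=M^{-1/2}Z_n(Y)\,\Theta\Big(\frac{Y/v_n-S}M\Big).$$
These functions and their $S$-derivatives are tame. Their defect is
$$\mathcal R_n=-i(\partial_S+v_n\partial_Y)f_n+\gamma_{n-1}b_{n-1}f_{n-1}+\gamma_n\bar b_nf_{n+1}.$$
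By (14), it comes only from the differences between the $\Theta$ factors with indices $n$ and $n\pm1$. It is supported in $|Y-n|\le1$, where those differences are $O(N^3/M)$. Therefore
$$
\sum_n\|\mathcal R_n(S)\|\lesssim N^4M^{-3/2}.\tag{19}
$$
At $S=0$ the $\Theta$ factors are supported in $Y<0$. So only $f_{n_0}$ is nonzero, and it has norm one. For $S\ge3M$ they are supported in $Y>N$. So only $f_N$ is nonzero, and it has norm one.

**Step 4: an approximate solution.** The product $b_mf_n$ vanishes unless $n\in\{m,m+1\}$. Thus (17) gives
$$
\begin{aligned}
\sum_m(B_m+B_m^*)\sum_nP_{n,\xi_n}f_n={}&\sum_nP_{n,\xi_n}\big(\gamma_{n-1}b_{n-1}f_{n-1}+\gamma_n\bar b_nf_{n+1}\big)\\
&+\sum_{n<N}\sum_{l\in\{-1,2\}}P_{n+l,\xi_n+lk_n}f_{n,l}+O(N^C\delta).
\end{aligned}
$$
Here $f_{n,-1}$ and $f_{n,2}$ are $\bar b_nf_n$ and $b_nf_{n+1}$ multiplied by constants of size at most $N^C$. We remove these terms using Lemma 5(c). With all envelopes evaluated at $S=\delta\tau$, define
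$$
\Psi(\tau)=e^{-iE\tau}\Big(\sum_nP_{n,\xi_n}f_n-\delta\sum_{n<N}\sum_{l\in\{-1,2\}}\frac{P_{n+l,\xi_n+lk_n}f_{n,l}}{E_{n+l}(\xi_n+lk_n)-E}\Big).
$$
By (15)–(19), for $0\le\tau\le6M/\delta=2T$,
$$\|(-i\partial_\tau+h)\Psi\|\lesssim\delta N^4M^{-3/2}+N^C\delta^2 .$$
Put $w_0=P_{n_0,\xi_{n_0}}f_{n_0}(0)$. Since $e^{-i\tau h}$ is unitary, Duhamel's formula gives
$$
\|e^{-i\tau h}w_0-e^{-iE\tau}P_{N,\xi_N}f_N(\delta\tau)\|\lesssim N^{-1}+N^C\delta,\qquad T\le\tau\le2T .
$$
Choose $p\ge C+1$, so that the right side is $O(1/N)$.

The final packet lies in level $N$. All but $o(1)$ of its mass has $|\xi-\xi_N|\le1$, and hence $\xi\le-\sqrt N$. For each such $\xi$, half of the mass of $\chi_N(x+\xi)$ lies in $x\ge-\xi\ge\sqrt N$. Each of the three projections therefore retains norm at least $2^{-1/2}-o(1)>2/3$.

Finally, $f_{n_0}(0,Y)=(v_{n_0}M)^{-1/2}\Theta(Y/(v_{n_0}M))$ is bounded in every $H^m$, and $\sqrt{n_0}+|\xi_{n_0}|\lesssim L^8$. This gives $\|w_0\|_{\Sigma^m}\lesssim_mL^{8m}$. ∎

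## 5. From the accelerator to the nonlinear equation

**Lemma 7 (averaging).** Suppose that $i\partial_tv=Hv+\nu\mathcal N(v)$ with $0<\nu\le1$, and that $\sup_t\|v(t)\|_{\mathcal H^1}\le Q$ with $Q\ge1$. Define
$$z(\nu t)=\frac1{2\pi}\int_t^{t+2\pi}e^{it'H}v(t')\,dt' .$$
Then $\|z\|_{\mathcal H^1}\le Q$ and, at all times,
$$\|e^{itH}v(t)-z(\nu t)\|+\|iz'-F(z)\|\lesssim Q^C\nu^{2/3}.$$

*Proof.* By (3), $\|\partial_t(e^{itH}v)\|\lesssim\nu Q^{2\sigma+1}$. Hence $\|v(t')-e^{-it'H}z(\nu t)\|\lesssim\nu Q^{2\sigma+1}$ for $t'\in[t,t+2\pi]$. Moreover,
$$iz'(\nu t)=\frac1{2\pi}\int_t^{t+2\pi}e^{it'H}\mathcal N(v(t'))\,dt' .$$
For $f,g$ of $\mathcal H^1$ norm at most $Q$, (3) gives $\|\mathcal N(f)-\mathcal N(g)\|\lesssim Q^{2\sigma}\|f-g\|_{L^3}\lesssim Q^C\|f-g\|^{2/3}$. Since $e^{itH}$ is $2\pi$-periodic, the claim follows. ∎

The next lemma loses only powers of the time, where a direct Gronwall argument would lose an exponential.

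**Lemma 8 (stability of chains).** For each $C_1$ there is $A_0$ with the following property. Fix $A\ge A_0$ and let $N^{-A}\le\eta\le N^{-A_0}$. Take a chain with $0\le J\le N^{C_1}$, and a unit vector $w_0$ for which $\max_j|\langle w_0,G_j\rangle|$ is negligible. Suppose that at all times
$$\|z\|_{\mathcal H^1}\le N^{C_1},\qquad\|iz'-F(z)\|+\|z(0)-U-\eta w_0\|\le N^{C_1}\eta^2 .$$
Then, for large $N$,
$$\|z(\tau)-e^{-i\omega\tau}U-\eta e^{-i\tau h}w_0\|\le\eta/N,\qquad0\le\tau\le N^{C_1}.$$

*Proof.* Here $C$ may depend on $C_1$, but not on $A$ or $A_0$. Put $r=e^{i\omega\tau}z-U$ and $p_j=\langle r,G_j\rangle$. We work on the maximal initial subinterval of $[0,N^{C_1}]$ on which $\|r\|\le2\eta$.

The $L^4_{t,x}$ Strichartz estimate, its dual, and (3) give
$$\|F(U+r)-F(U)-F'(U)r\|\le N^C\|e^{-itH}r\|^2_{L^4([0,2\pi]\times\mathbb R^2)}\lesssim N^C\|r\|^2 .$$
In $F(U)$ and $F'(U)$, all terms containing two different Gaussians are $O(e^{-cL^2})$, so their sum is negligible. By (5) and the symmetries of $F$,
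$$
ir'=(h-\omega)r+\frac{\sigma\omega}{2\pi}\sum_j\bar p_jG_j+O(N^C\eta^2).\tag{20}
$$
Likewise, $hG_j-G_j$ and $\langle G_i,G_j\rangle$, $i\ne j$, are negligible. Pair (20) with $G_j$ and use $1-\omega=\sigma\omega$ to obtain
$$ip_j'=2\sigma\omega\operatorname{Re}p_j+O(N^C\eta^2),\qquad p_j(0)=O(N^C\eta^2).$$
Integrate first the equation for $\operatorname{Re}p_j$, and then the equation for $\operatorname{Im}p_j$. This gives $|p_j|\le N^C\eta^2$.

Thus (20) reads $ir'=(h-\omega)r+O(N^C\eta^2)$. By unitarity,
$$\|r(\tau)-\eta e^{-i\tau(h-\omega)}w_0\|\le N^C\eta^2 .$$
For $A_0\ge C+1$ this is at most $\eta/N$, which closes the bootstrap. ∎

**Proposition 9.** There are $p_1,c_0>0$ and, for all large $N$, data $g_N$ such that $\|g_N\|_{\Sigma^m}\lesssim_mN^{-2}$ for every $m$, and the corresponding solution of (1) satisfies (2) throughout
$$I_N=[3N^{p_1},6N^{p_1}].$$

*Proof.* Take $U,w_0,J,T$ from Proposition 6. The products $\langle w_0,G_j\rangle$ are negligible, since $\|\Pi_{n_0}G_j\|\le(2\pi/n_0!)^{1/2}$. Set
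$$\eta=N^{-A},\qquad g_N=\eta^2(U+\eta w_0),\qquad\nu=\eta^{4\sigma}.$$
For a sufficiently large fixed $A$, we have $\|g_N\|_{\Sigma^m}\lesssim_m\eta^2(J+L^{8m})\lesssim_mN^{-2}$ for all $m$.

Let $u$ be the solution with data $g_N$. Then $v=\eta^{-2}u$ solves the equation in Lemma 7. Conservation of mass and energy gives $Q\le N^C$, with $C$ independent of $A$. Since $\nu^{2/3}\le\eta^2$, Lemmas 7 and 8 apply when $A$ is large enough. They give
$$u(t)=\eta^2e^{-itH}\big(e^{-i\omega\nu t}U+\eta e^{-i\nu th}w_0\big)+o(\eta^3)\quad\text{in }L^2,\qquad0\le\nu t\le2T .$$
For $\Lambda\in\mathcal P_{\sqrt N}$, the term $\Lambda e^{-itH}U$ is negligible, by the uniform $\Sigma^m$ bounds on $e^{-itH}G_j$. Proposition 6 therefore gives $\|\Lambda u(t)\|\ge\eta^3/2$ for $T\le\nu t\le2T$.

This time interval is $I_N$, with $p_1=p+10+4\sigma A$. On it, $t^{-1}\le\eta^4<\eta^3/2$. Also $t^{c_0}\le\sqrt N$ if $c_0=1/(4p_1)$. ∎

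## 6. Proofs of Theorems 1 and 3

**Lemma 10 (weak continuity).** Let $\beta_i\to x$ in $C^\infty_{\rm loc}$. Let $u_i$ solve $i\partial_tu_i=H_{\beta_i}u_i+\mathcal N(u_i)$, with uniformly bounded mass and energy. If $u_i(0)\rightharpoonup g$ in $L^2$ and $t_i\to t$, then $u_i(t_i)\rightharpoonup u(t)$ in $L^2$, where $u$ solves (1) with data $g$.

*Proof.* On every ball, $u_i$ is bounded in $L^\infty_tH^1$ and $\partial_tu_i$ is bounded in $L^\infty_tH^{-1}$. By the Rellich and Arzelà–Ascoli theorems, every subsequence has a further subsequence converging in $L^q_{\rm loc}$ for all $q<\infty$, locally uniformly in time. The limit lies in $L^\infty_t\mathcal H^1$ and solves (1) with data $g$. By uniqueness it is $u$. ∎

Fix a dense sequence $(e_i)_{i\ge1}$ in the unit sphere of $L^2$ and put $|f|_*=\sum_i2^{-i}|\langle f,e_i\rangle|$. This norm metrizes weak convergence on bounded sets.

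**Proof of Theorem 1.** Let $f\in\Sigma^\infty$, take $N_1$ large, and put $Q_0=\|f\|_{\mathcal H^1}+\sum_{N\ge N_1}\|g_N\|_{\mathcal H^1}$.

For each $N\ge N_1$ there is $\epsilon_N>0$ such that (2) holds on $I_N$ for all data $\phi$ with
$$\|\phi\|_{\mathcal H^1}\le Q_0,\qquad|\phi-g_N|_*<\epsilon_N .$$
Indeed, the proof of Proposition 9 gives the stronger bound $\|\Lambda u(t)\|>1/t$ for the three fixed projections $\Lambda\in\mathcal P_{\sqrt N}$. If this bound failed for data $\phi_i\rightharpoonup g_N$ at times $t_i\in I_N$, then Lemma 10 and weak lower semicontinuity of the norm would give a contradiction.

Translates $\mathcal T_bg$ tend weakly to zero as $|b|\to\infty$. We can therefore choose $y_N$ inductively so that
$$
\Big|\mathcal T_{y_N}^*\Big(f+\sum_{N_1\le N'<N}\mathcal T_{y_{N'}}g_{N'}\Big)\Big|_*<\frac{\epsilon_N}2,\qquad|\mathcal T_{y_{N'}}^*\mathcal T_{y_N}g_N|_*<2^{-N}\epsilon_{N'}\quad(N_1\le N'<N).
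$$
Set
$$u_0=f+\sum_{N\ge N_1}\mathcal T_{y_N}g_N .$$
Since $\mathcal T_b$ preserves the $\Sigma^m$ norms, $\|u_0-f\|_{\Sigma^m}\lesssim_m1/N_1$ for every $m$. By construction, $|\mathcal T_{y_N}^*u_0-g_N|_*<\epsilon_N$ for all $N\ge N_1$.

Translations in $y$ commute with the flow and with the three projections. Hence the solution with data $u_0$ satisfies (2) on every $I_N$, $N\ge N_1$. These intervals cover a half-line, which proves the first assertion.

For each $k$, the data satisfying (2) at some time $t>k$ form an open set, which we have just shown to be dense. The intersection over $k$ is a dense $G_\delta$. This use of Baire's theorem follows [H, GG]. ∎

**Proof of Theorem 3.** Since the field is bounded with all derivatives, the graph norms of powers of $H_\beta$ are equivalent to the norms defined by covariant derivatives. The Brezis–Gallouët argument [BG], with the logarithmic $L^\infty$ bound applied to $|u|$, gives global solutions in $\mathcal H^\infty_\beta$ with conserved mass and energy.

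Define
$$\mathcal M_Xg=e^{-i\beta(X)y}g(x-X,y),\qquad\beta_X=\beta(X+\cdot)-\beta(X).$$
Then $\mathcal M_X$ commutes with $\mathcal N$, and $\mathcal M_X^*H_\beta\mathcal M_X=H_{\beta_X}$. As $X\to+\infty$, we have $\beta_X\to x$ in $C^\infty_{\rm loc}$, while $\mathcal M_X$ and $\mathcal M_X^*$ tend weakly to zero. Since $|\beta_X(x)|\lesssim|x|$, we also have, uniformly in $X$,
$$\|(1+H_\beta)^m\mathcal M_Xg\|\lesssim_m\|g\|_{\Sigma^{2m}}.$$

Fix a bound for mass and energy. For each $N$ there are $X_N^0$ and $\epsilon_N>0$ with the following property. If $X\ge X_N^0$, then solutions of the $\beta_X$ equation obeying that bound and $|u(0)-g_N|_*<\epsilon_N$ satisfy
$$\|(1+H_{\beta_X})^mu(t)\|>t^{2c_0m-1},\qquad m\le N,\quad t\in I_N .$$
This follows by contradiction from Proposition 9 and Lemma 10, since $(1+H_{\beta_{X_i}})^mu_i(t_i)\to(1+H)^mu(t)$ in distributions.

Now repeat the preceding induction, starting from any $f\in\mathcal H^\infty_\beta$ and using $\mathcal M_{X_N}$, with $X_N\ge X_N^0$, in place of $\mathcal T_{y_N}$. ∎

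## 7. Proof of Proposition 2

By interpolation with $\mathcal H^1$, it suffices to treat even integers $s=m=2k$. Constants here may depend on $m$, mass and energy. Work on $I=[t_0,t_0+1]$ and let $X=1+\|H^ku(t_0)\|$.

Call *good* the spatial integral of a product of at least four factors $\nabla_A^{j_i}u$ or their conjugates, where $j_i\le m$, $\sum j_i\le2m$, and at most one $j_i$ equals $m$. To estimate it, put the three factors of highest order in $L^4_{t,x}$ and the others in $L^\infty_tL^q_x$ with $q<\infty$. By (3), (4) and interpolation, a factor of order $j$ costs $X^{(j-1)_+/(m-1)}$ in the first case and $X^{j/(m-1)}$ in the second. The exponents add up to at most $(2m-3)/(m-1)$. So the integral over $I$ of a good term is $O(X^{2-1/(m-1)})$.

Put $W=\sigma|u|^{2\sigma-2}u^2$ and $v=H^{k-1}u$. The Leibniz rule for $\nabla_A$ gives
$$\frac d{dt}\|H^ku\|^2=2\operatorname{Im}\int W(\overline{Hv})^2+\text{good terms}.$$
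Let $P=\operatorname{Re}\int W\,\overline{\nabla_Av}\cdot\overline{\nabla_Av}$. Using the equation, one integration by parts and $\nabla_A\cdot\nabla_A=-2H-1$, we find
$$\frac{dP}{dt}=-4\operatorname{Im}\int W(\overline{Hv})^2+\text{good terms}.$$
Thus the derivative of $\|H^ku\|^2+P/2$ is a sum of good terms. By (3), $|P|\lesssim\|\nabla_Av\|_{L^3}^2\lesssim X^{2-1/(m-1)}$. Consequently
$$\|H^ku(t_0+1)\|^2\le\|H^ku(t_0)\|^2+CX^{2-1/(m-1)} .$$
Iteration gives $\|u(t)\|_{\mathcal H^m}\lesssim(1+t)^{m-1}$. ∎

## 8. Proof of Theorem 4

Here $\sigma=1$, and a single dilated Gaussian replaces the chain. Identify a radial function $\psi$ with $u=e^{-ixy/2}\psi$, and put $\varrho=(x^2+y^2)/2$. On this invariant class,
$$H+\tfrac12=-\tfrac12\Delta+\tfrac14\varrho .$$
After scaling and a phase change, it suffices to prove the assertion for radial solutions of (1) and the norm $\mathcal H^s$.

By the lens transform, $\int_0^{2\pi}\!\int|e^{-itH}u|^4$ is a constant multiple of $\int_{\mathbb R}\int|e^{it\Delta}\psi|^4$; see [FGH, GHT]. The latter is invariant under the unitary dilation $\mathcal S\psi=\ell\,\psi(\ell\,\cdot)$. Since $F$ is a multiple of its gradient, $F$ commutes with $\mathcal S$. Fix $\ell>1$ with $\frac\epsilon4(\ell^2/2)^{s/2}\ge1/\epsilon$.

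The radial functions in level $n$ are spanned by $\phi_n=(2\pi)^{-1/2}\mathrm L_n(\varrho)G$, where $\mathrm L_n$ is the Laguerre polynomial. Hence $h_0\phi_n=\lambda_n\phi_n$, with
$$\lambda_n=2\int_0^\infty\mathrm L_n(\varrho)^2e^{-2\varrho}d\varrho=4^{-n}\binom{2n}n .$$
Put $\tau_N=\pi/(\lambda_N-\lambda_{N+1})\asymp N^{3/2}$. For each fixed $k$, $\tau_N(\lambda_N-\lambda_{N+k})\to\pi k$.

Let $d(\theta)=\sum d_ke^{ik\theta}$ be a trigonometric polynomial with $\sum|d_k|^2=1$, and set $w_0=\sum d_k\phi_{N+k}$. We have
$$\mathcal S^{-1}(H+\tfrac12)\mathcal S=-\tfrac{\ell^2}2\Delta+\tfrac1{4\ell^2}\varrho,\qquad\varrho\phi_n=(2n+1)\phi_n-(n+1)\phi_{n+1}-n\phi_{n-1}.$$
It follows that all moments of the spectral measure of $H/N$ in the state $\mathcal Sw_0$ converge to those of
$$\Omega(\theta)=\ell^2\cos^2(\theta/2)+\ell^{-2}\sin^2(\theta/2)$$
under the probability measure $|d|^2d\theta/2\pi$. The limit law has compact support, so the measures converge weakly and their $s$-th moments converge too. Up to a common phase and $o(1)$, the evolution $e^{-i\tau_Nh_0}$ replaces $d(\theta)$ by $d(\theta+\pi)$.

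Now $\Omega(\pi)=\ell^{-2}$ and $\Omega(0)=\ell^2$. Fix $d$ sufficiently concentrated near $\pi$. Then, for large $N$,
$$
\|\mathcal Sw_0\|_{\mathcal H^s}\le N^{s/2},\qquad\|\mathbf 1_{H\ge\ell^2N/2}\,\mathcal Se^{-i\tau_Nh_0}w_0\|\ge\tfrac23.\tag{21}
$$

Take
$$\eta^3=\tfrac\epsilon2N^{-s/2},\qquad u(0)=\eta^2\mathcal S(G+\eta w_0).$$
By (21), $\|u(0)\|_{\mathcal H^s}\le\epsilon$ for large $N$. Apply Lemma 7 to $\eta^{-2}u$, with $\nu=\eta^4$. Then apply Lemma 8 to $\mathcal S^{-1}z$, with $J=0$ and $U=G$. Since $\ell$ is fixed, the hypotheses hold for large $N$ with an absolute constant $C_1$, provided $s>s_0:=6A_0(C_1)$. At $t=\tau_N/\nu$ we obtain
$$u(t)=\eta^2e^{-itH}\mathcal S\big(e^{-i\omega\tau_N}G+\eta e^{-i\tau_Nh_0}w_0\big)+o(\eta^3)\quad\text{in }L^2 .$$
The part of $\mathcal SG$ above level $\ell^2N/2$ is negligible. By (21),
$$\|u(t)\|_{\mathcal H^s}\ge\tfrac12\eta^3(\ell^2N/2)^{s/2}=\tfrac\epsilon4(\ell^2/2)^{s/2}\ge1/\epsilon .\qquad∎$$
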